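\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\vv}{\mathbb{V}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ff}{\mathcal{F}}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Diff}{Diff}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\title[Bounds for the Iitaka fibration in unbounded dimension]{\bf Uniform bounds for the Iitaka fibration in unbounded dimension}
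\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\pagestyle{headings}
\begin{abstract}
We bound the degree of a pluricanonical system defining the Iitaka fibration independently of the Albanese variety of the general fiber. In particular, if the fiber is an abelian variety of any dimension, the bound depends only on the Kodaira dimension. The proof rests on a gap theorem for the pseudo-effective threshold of Hodge bundles of weight one and arbitrary rank.
\end{abstract}
\maketitle

\section{Introduction}
We work over $\cc$. The study of uniform bounds for the Iitaka fibration has been guided by a conjecture of Hacon and M$^{\text{c}}$Kernan \cite{HM}.
\begin{conjecture}\label{conj}
For every $n$ there is an integer $m_n>0$ such that $|m_nK_X|$ defines the Iitaka fibration of every smooth projective $n$-fold $X$ with $\kappa(X)\geq 0$.
\end{conjecture}
Varieties of general type were treated in \cite{HM}, \cite{Tak} and \cite{Tsu}. In the other cases one uses the canonical bundle formula of Fujino and Mori \cite{FM}. It brings in two invariants of a very general fiber $F$ of the Iitaka fibration $X\dashrightarrow Y$. One is the least $b>0$ with $|bK_F|\neq\emptyset$. The other is the middle Betti number $\beta$ of a smooth model $\widetilde F$ of the cyclic cover defined by $|bK_F|$. Bounds in terms of $b$ and $\beta$ were found in \cite{FM} for $\kappa=1$ and in \cite{VZ} for $\kappa=2$. Pacienza \cite{Pac} obtained one when $Y$ is not uniruled and the moduli part is big. Di Cerbo \cite{DC} made it effective, and asked for a uniform gap in the pseudo-effective threshold, which would cover uniruled bases. Birkar and Zhang found this gap and proved the following.
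\begin{theorem}[Birkar--Zhang \cite{BZ}]\label{bz}
There is an integer $m(n,b,\beta)$ such that $|mK_X|$ defines the Iitaka fibration whenever $m(n,b,\beta)$ divides $m$.
\end{theorem}
Conjecture \ref{conj} has recently been proved by OpenAI \cite{OAI1}. Hu, Liu and Shen \cite{HLS} gave another proof, by bounding in each dimension the rank of the Hodge structure generated by the top form of a Calabi--Yau variety.

All these bounds grow with the fiber, and it is natural to ask how much of the fiber really matters. We show that its Albanese variety does not matter at all, and that $b$ enters only through the obvious necessary condition that it divide $m$. Let $G$ be a general fiber of the Albanese map of $\widetilde F$ and let $k=\dim G$. Let $r(X)$ be the rank of the smallest rational Hodge substructure of $H^k(G,\qq)$ whose complexification contains $H^{k,0}(G)$. Thus $r(X)$ is at most the middle Betti number of $G$. Our main theorem is the following.
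\begin{theorem}\label{main}
For all $\kappa$ and $r$ there is an integer $m(\kappa,r)$ with the following property. Let $X$ be a smooth projective variety, of any dimension, with $\kappa(X)=\kappa\geq0$ and $r(X)\leq r$. Then $|mK_X|$ defines the Iitaka fibration for every $m\geq m(\kappa,r)$ divisible by $b$. The Iitaka volume of $X$ is at least $m(\kappa,r)^{-\kappa}$.
\end{theorem}
If $F$ is birational to an abelian variety, then $b=1$ and $G$ is a point.
\begin{corollary}\label{abelian}
If the general fiber of the Iitaka fibration of $X$ is birational to an abelian variety, then $|mK_X|$ defines the fibration for every $m\geq m(\kappa(X),1)$.
\end{corollary}
Combining Theorem \ref{main} with the bound of \cite{HLS} we get the next statement, where $q(F)=h^1(F,\oo_F)$.
\begin{corollary}\label{irreg}
For every $d$ there is an integer $m(d)$ such that, if $\dim X-q(F)\leq d$, then $|mK_X|$ defines the Iitaka fibration for every $m\geq m(d)$ with $|mK_F|\neq\emptyset$.
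\end{corollary}
Since $b$ is now known to be bounded in each dimension, this sharpens Conjecture \ref{conj}. It is not a new proof of the conjecture. Theorem \ref{main} and Corollary \ref{abelian} do not use \cite{OAI1}, \cite{HLS} or abundance. Our constants are not effective.

The dependence on $r$ cannot be removed, and $m(d)$ grows at least doubly exponentially, already for $\kappa=b=1$; see Example \ref{example}. These examples have rational base. In the setting of \cite{Pac} and \cite{DC} no such examples exist, as we deduce quickly from a theorem of Birkar \cite{Bir2}.
\begin{theorem}\label{nonuni}
For every $\kappa$ there is an integer $m'(\kappa)$ such that, if $\kappa(X)=\kappa$ and $Y$ is not uniruled, then $|mK_X|$ defines the Iitaka fibration for every $m\geq b\,m'(\kappa)$ divisible by $b$.
\end{theorem}
The difficulty in Theorem \ref{main} is that the moduli part contains the Hodge bundle $\lambda$ of a family of abelian varieties of unbounded dimension. Its denominators are unbounded, so the results of \cite{BZ} do not apply to it. Two facts replace the bound on the denominators. First, a boundary coefficient away from one forces a bounded power of the local monodromy to have few nontrivial eigenvalues. Second, $\lambda$ dominates the degenerate fibers, weighted by their toric rank, up to an absolute constant. In Section 2 we use these facts to define a class of generalized pairs which is closed under adjunction. In Section 3 we prove a gap for the pseudo-effective threshold in this class, by an induction modelled on \cite{HMX} and \cite{BZ}. In Section 4 we show that the base of the Iitaka fibration belongs to the class.

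\section{Hodge bundles}
Our conventions are those of \cite{KM}, and those of \cite[Section 4]{BZ} for generalized pairs. We omit the word generalized, and all divisors have rational coefficients.
\begin{definition}
A weight one datum on a normal variety $Z$ consists of a polarizable integral variation of Hodge structure $\vv$ of type $(1,0),(0,1)$ on a smooth dense open set $U\subset Z$, and a finite abelian group $A$ acting on $\vv$ by automorphisms.
\end{definition}
There is no restriction on the rank $2g$ of $\vv$ or on the order of $A$. We write $\ff$ for the bundle of $(1,0)$-classes, with its Hodge metric, and $T_P$ for the local monodromy around a prime divisor $P$. We can twist $\vv$ by any homomorphism $\pi_1(U)\to A$. We say that $T$ is unipotent modulo $A$ if $\zeta T$ is unipotent for some $\zeta\in A$. We recall four standard facts; see \cite{Sch}, \cite{CKS}, \cite{Kaw}, \cite{Kol} and \cite[Section 4.2]{Del}.

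\smallskip
(H1) If $\omega$ is a rational section of $\det\ff$ and $t$ is a local equation of $P$, then $\|\omega\|=|t|^{\ord_P\omega+o(1)}$ near a general point of $P$, with $\ord_P\omega\in\qq$. The divisors $\sum(\ord_P\omega)P$ on the models of $Z$ form a b-divisor $\lambda=\lambda(\vv)$, defined up to $\qq$-linear equivalence. It descends to a nef divisor on any smooth projective model on which the complement of $U$ has simple normal crossings. It commutes with pull-back and is not changed by twisting. The same construction applies to the top piece of the Hodge filtration in any weight.

(H2) The dual bundle $\ff^\vee$ is Griffiths seminegative. Over a punctured disc, its sections of norm $O(|t|^{-\epsilon})$ for all $\epsilon>0$ form the canonical extension. This has a frame $e_1,\dots,e_g$ with $\|e_j\|=|t|^{c_j+o(1)}$, where $c_j\in[0,1)$, and $\|e_1\wedge\dots\wedge e_g\|=|t|^{\sum c_j+o(1)}$. The eigenvalues of the monodromy $T$ are the roots of unity $e^{\pm2\pi ic_j}$. We put $c(T)=\sum c_j$. Thus $\ord_P\omega\equiv-c(T_P)$ modulo $\zz$. For $u\geq1$ and $\zeta\in A$ we define $c(\zeta T_P^u)$ by pulling back along $t=\tau^u$ and twisting by $\zeta$.

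(H3) Let $E$ be a component of a simple normal crossing divisor containing the complement of $U$. The weight one graded piece $\vv_E$ of the limit mixed Hodge structure along $E$ is a weight one datum on $E$. Its group $A_E$ is generated by $A$ and the semisimple part of $T_E$, and a different choice of equation for $E$ changes it by a twist. We have $\lambda|_E\sim_\qq\lambda(\vv_E)$. If another component $C$ meets $E$ along $Q$, then for some $\zeta\in A_E$ the numbers $c_j$ of $\zeta T_Q$ on $\vv_E$ are among those of $T_C$ on $\vv$, counted with multiplicity. Hence $c(\zeta T_Q)\leq c(T_C)$.

(H4) If $Z$ is projective and the monodromy group is virtually abelian, then it is finite and $\lambda\sim_\qq0$.
\smallskip

The first lemma is a rough form of the Reid--Tai estimate; compare \cite{KL}.
\begin{lemma}\label{rt}
If $c(T)\leq2$, then at most $50$ eigenvalues of $T$, counted with multiplicity, are different from $1$.
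\end{lemma}
\begin{proof}
For $e\geq2$ the sum of $1-\operatorname{Re}\xi$ over the primitive $e$-th roots of unity is $\varphi(e)-\mu(e)\geq\varphi(e)/2$. The characteristic polynomial of $T$ is rational. So the number of eigenvalues in question is at most $4\sum_j(1-\cos2\pi c_j)\leq8\pi c(T)<51$.
\end{proof}
From now on $p$ is a positive integer divisible by every $e$ with $\varphi(e)\leq50$. In particular $p>52$. If $c(T)\leq2$, then $T^p$ is unipotent and $c(T)\in\frac1p\zz$.

Let $\rho_P$ be the rank of the logarithm of the unipotent part of $T_P$. The next lemma is a version of the lower bounds for the Faltings height in \cite{Aut} and \cite{dJS}. We give a proof, because the independence of $g$ is essential.
\begin{lemma}\label{theta}
Let $Z$ be projective. For each $P$ let $m_P\geq1$ be such that $T_P^{m_P}$ is unipotent modulo $A$. Then
\[
\lambda_Z-\sum_P\frac{\rho_P}{52\,m_P}P
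\]
is $\qq$-linearly equivalent to an effective divisor.
\end{lemma}
\begin{proof}
We only use that $m_P$ times the logarithm of the unipotent part of $T_P$ is integral. Replacing $\vv$ by $(\vv\oplus\vv^\vee)^4$ multiplies $\lambda$ and $\rho_P$ by $8$. So by Zarhin's trick \cite{Zar} we may assume that $\vv$ is principally polarized.

Fix an even integer $l$. Let $Z'\to Z$ be a finite cover, with $Z'$ normal, which trivializes a level structure of sufficiently divisible level. The local monodromies on $Z'$ are unipotent. The squares of the theta constants $\theta[a,a']$, for $a,a'\in\frac1l\zz^g/\zz^g$, are sections of $\det\ff$, and a change of symplectic basis permutes them up to roots of unity.

Let $P'$ lie over $P$ with ramification index $e$, and suppose $\rho=\rho_P>0$. In a suitable symplectic basis the period matrix near $P'$ is $\frac{\log t}{2\pi i}\,eq$ plus a holomorphic matrix. Here $q$ is a positive definite form in the first $\rho$ coordinates, and $m_Pq$ is integral. The Fourier expansion gives
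\[
\ord_{P'}\theta[a,a']^2\geq e\min_{x\in\zz^g}q(x+a).
\]
The theta divisor has measure zero and the $l$-torsion points equidistribute. Hence the proportion of theta constants which vanish identically tends to $0$ as $l\to\infty$. Average the divisors of the remaining squares, push forward to $Z$ and divide by the degree. We get an effective divisor $\qq$-linearly equivalent to $\lambda_Z$, whose coefficient at $P$ is at least
\[
\int_{\rr^\rho/\zz^\rho}\min_{x\in\zz^\rho}q(x+a)\,da-o(1).
\]
The Voronoi cell of $m_Pq$ has volume at least $1$. So the mean of the squared length over it is at least the mean over a Euclidean ball of volume $1$. The radius $R$ of this ball satisfies $R^2\geq\rho/(2\pi\mathrm e)$, and the mean is $R^2\rho/(\rho+2)\geq\rho/(6\pi\mathrm e)$. As $6\pi\mathrm e<52$ and only finitely many $\rho_P$ are nonzero, it suffices to take $l$ large.
\end{proof}
\begin{corollary}\label{gm}
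Let $Z=\pp^1$ and suppose that $T_P$ is unipotent modulo $A$ for all $P\neq0,\infty$. If $\deg\lambda<1/52$, then $\deg\lambda=0$.
\end{corollary}
\begin{proof}
By Lemma \ref{theta}, for $P\neq0,\infty$ we have $\rho_P=0$, so $T_P$ is given by an element of $A$. The monodromy group is therefore abelian, and (H4) applies.
\end{proof}
We can now define the pairs we work with.
\begin{definition}\label{adm}
An admissible pair $(Z,\Delta)$ consists of a normal projective variety $Z$ and a sum $\Delta=B+\lambda+N$, where
\begin{enumerate}
\item $B=\sum B_PP$ has coefficients in $[0,1]$;
\item $\lambda$ comes from a weight one datum, and $pN$ is a nef Cartier divisor on some birational model;
\item for every prime divisor $P\subset Z$ with $B_P<1$ there are an integer $u=u_P\geq1$ and $\zeta\in A$ such that
\[
c(\zeta T_P^u)\leq1-u(1-B_P)\qquad\text{and}\qquad u(1-B_P)\in\tfrac1p\zz.
\]
\end{enumerate}
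Its boundary is $B$ and its nef part is $\lambda+N$.
\end{definition}
Condition (3) gives $B_P\geq1-1/u_P$ and $B_P\in\frac1{pu_P}\zz$. So the nonzero coefficients are at least $1/p$, and only finitely many values lie below $1-\epsilon$. We can take $m_P=pu_P$ in Lemma \ref{theta}, and $m_P=1$ if $B_P=0$.

Admissibility is a condition in codimension one. It is preserved by birational contractions, by raising a coefficient to $1$, and by restriction to a general fiber of a contraction. It is also preserved by passing to a higher model, if the exceptional divisors get coefficient $1$. The main point is that it is preserved by adjunction.
\begin{proposition}\label{adj}
Put $\delta_0=1/(4p^2)$. Let $(Z,E+\Delta')$ be a $\qq$-factorial admissible pair, where the prime divisor $E$ has coefficient $1$. Suppose that $(Z,E+t\Delta')$ is lc for some $t\geq1/(1+\delta_0)$. Then the pair $(E^\nu,\Delta_E)$ defined on the normalization of $E$ by
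\[
K_{E^\nu}+\Delta_E=(K_Z+E+\Delta')|_{E^\nu}
\]
is admissible, with the same $p$ and with weight one datum $\vv_E$.
\end{proposition}
\begin{proof}
Condition (2) follows from (H3). Let $Q\subset E^\nu$ be a prime divisor and let $B_Q$ be its coefficient in the boundary. We may cut by general hyperplanes and work on a surface germ. If $(Z,E)$ is not plt there, then the point is an lc center of $(Z,E)$. In this case no other boundary component passes through it, the nef part descends to the germ, and $B_Q=1$.

Otherwise the germ is the quotient of a smooth germ $S$ by a cyclic group of order $e$ acting freely outside the origin, and the preimage of $E$ is a smooth curve $\{x=0\}$, which we still call $E$. Then $B_Q=1-(1-s)/e$, where $s$ is the coefficient given by adjunction on $S$. Explicitly,
\[
s=\sum_jn_jB_j+\mu(\lambda)+\mu(N),\qquad\mu(\lambda)=\sum_C(\lambda_W\cdot C)\ord_C(x).
\]
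Here the $P_j$ are the curve germs on $S$ other than $E$, $B_j$ is the coefficient of $P_j$ and $n_j=P_j\cdot E$. The second sum runs over the exceptional curves of a high log resolution $\pi:W\to S$. Equivalently, $\mu(\lambda)$ is the intersection number of $\pi^*\lambda_S-\lambda_W$ with the strict transform of $E$. The number $\mu(N)$ is defined in the same way, so it lies in $\frac1p\zz_{\geq0}$. By hypothesis $s\leq1+\delta_0$.

Call $P_j$ thin if $B_j<1$ and (3) holds with $u=1$, and thick otherwise. Thick branches have $B_j\geq1/2$.

\smallskip
\emph{Step 1. On a smooth germ with no thick branches and $s\leq2$, we have $s\in\frac1p\zz$ and $c(\zeta T_Q)\leq s$ for some $\zeta\in A_E$.}

The first homology of the complement of finitely many branches is free on the meridians. So after a twist we may assume that $c(T_{P_j})\leq B_j$ for all $j$, and both numbers lie in $\frac1p\zz$. Extracting a root of $x$ changes neither $s$ nor the claim, so we may also assume that $T_E$ is unipotent.

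Push forward the canonical extension of $\ff^\vee$ from $W$ to $S$. The reflexive hull is free; let $v_1,\dots,v_g$ be a frame. By (H2) each $\log\|v_i\|$ is plurisubharmonic and extends across the punctured branches, hence across the origin. So the $v_i$ have bounded norm, and they belong to the canonical extension on $W$. Let $C$ be the exceptional curve meeting the strict transform of $E$, and put $v=v_1\wedge\dots\wedge v_g$. Then
\[
\ord_Cv\in c(T_C)+\zz_{\geq0}.
\]
On the other hand, the divisor of $v$ represents $-\lambda$, and on $S$ it equals $\sum c(T_{P_j})P_j$. Intersecting with the strict transform of $E$ gives
\[
\ord_Cv=\sum_jn_jc(T_{P_j})+\mu(\lambda).
\]
Therefore $s\in c(T_C)+\frac1p\zz_{\geq0}$. In particular $c(T_C)\leq2$, so $c(T_C)\in\frac1p\zz$. We conclude by (H3).

\smallskip
\emph{Step 2. Let $S$ be a toric surface germ, and let $x$ be a monomial vanishing at the origin. Suppose that the monodromy around every branch outside the toric boundary is unipotent modulo $A$. If $\mu(\lambda)=\sum_C(\lambda_W\cdot C)\ord_C(x)<1/p$, then $\mu(\lambda)=0$.}

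Take a toric resolution $S'\to S$ on which the other branches of the complement of $U$ avoid the nodes of the toric boundary. Then $\lambda$ descends to $S'$ near the nodes, and $\mu(\lambda)=\sum(\lambda_{S'}\cdot C)\ord_C(x)$, summed over the exceptional curves $C\cong\pp^1$ of $S'$. Adjunction gives
\[
\lambda_{S'}\cdot C=\deg\lambda(\vv_C)+\sum_Qs_Q.
\]
Here $Q$ runs over the points of $C$ other than the two nodes, and $s_Q$ is the number of Step 1 for $(S',C)$ at $Q$, with all $B_j$ and $N$ equal to zero. All terms are nonnegative and smaller than $1/p$. By Step 1, $s_Q=0$ and $T_Q$ is unipotent modulo $A_C$. By Corollary \ref{gm}, $\deg\lambda(\vv_C)=0$.

\smallskip
\emph{Step 3.} We return to our germ. Let $\nu$ be the sum of the $n_j$ over the thick branches. Then $\nu\leq2$. If $\nu=0$, Step 1 gives $s\leq1$, and it gives (3) with $u=e$ when $s<1$.

Suppose $\nu=1$. We may take the thick branch to be $P_0=\{y=0\}$. Write $s=B_0+s_1$. If $B_0<1$, let $u=u_{P_0}$ and extract a $u$-th root of $y$. The crepant pull-back has only thin branches, and its adjunction coefficient is $s'=1-u(1-s)$. So if $s<1$, Step 1 gives (3) at $Q$ with the integer $eu$. It remains to exclude $s>1$. In that case $s_1>0$. If $s_1<1/p$, then all other $B_j$ and $\mu(N)$ vanish, and $\mu(\lambda)=0$ by Step 2, a contradiction. So $s_1\geq1/p$. Then $1-B_0>1/(2p)$ and $u<2p$. This gives $1<s'<1+1/p$, contrary to Step 1.

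Suppose $\nu=2$. Since $s\leq1+\delta_0$, the thick branches have $B_j=1/2$ and $u=2$, so the squares of their monodromies are unipotent modulo $A$. The other $B_j$ and $\mu(N)$ vanish, and $\mu(\lambda)\leq\delta_0$. In suitable coordinates the union of the thick branches is $y^2=h(x)$, with $h\neq0$. The double cover $w^2=y^2-h(x)$ is a toric germ whose toric boundary is $\{x=0\}$. On it $\mu(\lambda)$ is doubled, and Step 2 shows that it vanishes. Hence $s=1$ and $B_Q=1$.
\end{proof}

\section{Pseudo-effective Threshold}
In this section $p$ is fixed. We prove the following gap theorem. Part (G) is the form of \cite[Question 4.6]{DC} that we need.
\begin{theorem}\label{gap}
For every $d$ there is $\delta=\delta(d,p)>0$ such that the following hold for every admissible pair $(Z,\Delta)$ with $1\leq\dim Z\leq d$.
\begin{itemize}
\item[(L)] If $Z$ is $\qq$-factorial and $(Z,(1-\delta)\Delta)$ is klt, then $(Z,\Delta)$ is lc.
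\item[(G)] If $(Z,\Delta)$ is lc and $K_Z+\Delta$ is big, then $K_Z+(1-\delta)\Delta$ is big.
\item[(C)] Let $\Theta=B'+t(\lambda+N)$, with $(1-\delta)B\leq B'\leq B$ and $1-\delta\leq t\leq1$. If $(Z,\Theta)$ is lc and $K_Z+\Theta\equiv0$, then $K_Z+\Delta$ is not ample.
\end{itemize}
\end{theorem}
We freely use dlt models, extractions and Mori fiber spaces as in \cite[Lemmas 4.4--4.6]{BZ}. We also need a special case of \cite[Theorems 1.3 and 8.1]{BZ}.
\begin{theorem}[Birkar--Zhang]\label{bz2}
There are $m_0\geq1$ and $e_0\in(0,1)$, depending only on $d$ and $p$, with the following property. Let $W$ be smooth and projective of dimension $d$, let $\Sigma$ be a reduced simple normal crossing divisor, and let $pN$ be nef and Cartier. If $K_W+\Sigma+N$ is big, then $|m_0(K_W+\Sigma+N)|$ is birational and $K_W+e_0(\Sigma+N)$ is big.
\end{theorem}
The following cover will be used twice. Let $\Gamma$ be the group generated by the monodromy of $\vv$ and the image of $A$, which we still denote by $A$. Let $\Gamma'\subset\Gamma$ be the normal subgroup acting trivially modulo $3$. It is torsion free, so $\Gamma'A=\Gamma'\times A$. The \emph{level cover} is the Galois cover defined by $\pi_1(U)\to\Gamma/\Gamma'A$. On it, a twist of $\vv$ has monodromy in $\Gamma'$. If $T_P$ has finite order $e_P$ in $\Gamma/A$, then the ramification index over $P$ is $e_P$, and this twist has trivial local monodromy over $P$.

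We call an admissible pair $(W,\Delta)$ log smooth if $W$ is smooth, $N$ descends to $W$, and $\supp B$ and $W\setminus U$ lie in one simple normal crossing divisor. The next result lets us trade $\lambda$ for a reduced divisor.
\begin{proposition}\label{hyp}
Let $(W,\Delta)$ be a log smooth admissible pair. Let $\Sigma$ be the sum of the prime divisors $P$ with $B_P>0$ or $\rho_P>0$. Then
\begin{enumerate}
\item $p\Delta-(\Sigma+N)$ is pseudo-effective;
\item if $K_W+\Delta$ is big, then $K_W+\Sigma+N$ is big.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\supp B\leq pB$. The other components of $\Sigma$ have $m_P=1$, so (1) follows from Lemma \ref{theta}.

For (2) we follow an argument of Campana and P\u aun \cite{CP}. The level cover is \'etale over $W\setminus\Sigma$, and there it has a period map to a fine moduli space of polarized abelian varieties. If this map is constant, then $\lambda\sim_\qq0$ and we are done. Otherwise let $(S,\Sigma_S)$ be a log smooth compactification of a resolution of the closure of its image. By \cite{BC}, $K_S+\Sigma_S$ is big. Take a smooth model $W'\to W$ of the level cover, with a morphism $h:W'\to S$, such that the reduced preimage $\Sigma'$ of $\Sigma$ has simple normal crossings. The line bundle $L=h^*(K_S+\Sigma_S)$ is a subsheaf of $\Omega^j_{W'}(\log\Sigma')$, where $j=\dim S$. As $\lambda$ is pulled back from $S$, the divisor $L-\epsilon\lambda$ is pseudo-effective for some $\epsilon>0$.

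Put $D_t=K_{W'}+\Sigma'+N+t\lambda$. Then $D_1$ is big. Suppose that $D_t$ is pseudo-effective for a rational $t\geq0$. For an ample $\qq$-divisor $H$, choose a general effective $H'\sim_\qq N+t\lambda+H$ with small coefficients. By \cite[Theorem 1.3]{CP}, every torsion free quotient of a tensor power of the orbifold cotangent bundle of $(W',\Sigma'+H')$ has pseudo-effective determinant. That bundle contains the pull-back of $\Omega^1_{W'}(\log\Sigma')$. Take the quotient of its $j$-th exterior power by the saturation of $L$, and let $H$ tend to $0$. We find that $\binom{\dim W-1}{j-1}D_t-L$ is pseudo-effective. So $D_{t-\epsilon'}$ is pseudo-effective, for a rational $\epsilon'>0$ independent of $t$.

It follows that $D_t$ is pseudo-effective for some $t<0$, and hence $D_0$ is big. Its push-forward to $W$ is a multiple of $K_W+\Sigma+N$.
\end{proof}
We first treat Fano varieties with mild singularities.
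\begin{lemma}\label{bounded}
Fix $d$ and $\epsilon>0$. There is $\eta>0$ with the following property. Let $(Z,\Delta)$ be admissible, where $Z$ is a $\qq$-factorial Fano variety of dimension $d$ and Picard number one. If $t<1$, $(Z,t\Delta)$ is $\epsilon$-lc and $K_Z+t\Delta\equiv0$, then $t\leq1-\eta$.
\end{lemma}
\begin{proof}
Suppose there is a sequence of such pairs with $t\to1$. The varieties $Z$ are bounded by \cite[Theorem 1.1]{Bir1}. Let $C$ be a general complete intersection curve of bounded degree. Then $\Delta\cdot C$ is bounded, and $(K_Z+\Delta)\cdot C=(1-t)\Delta\cdot C$ is positive and tends to $0$. We get a contradiction by showing that this number has bounded denominator.

We may assume $B_P\leq1-\epsilon/2$ for all $P$. So the $u_P$ are bounded, $(Z,\supp B)$ is bounded, and $(K_Z+B+N)\cdot C$ has bounded denominator. By Lemma \ref{theta} the $\rho_P$ are bounded. By Lemma \ref{rt}, with $\zeta$ as in Definition \ref{adm}, the rank of $\zeta T_P^{u_P}-1$ is then at most a constant $R$.

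Write $\vv_\qq=\vv'\oplus\vv''$, where $\vv'$ is the sum of the simple $\qq[A]$-submodules of dimension at most $R$, and $\vv''$ is the sum of the others. Both are subvariations, and $\lambda=\lambda'+\lambda''$ accordingly. The group $A$ acts on $\vv'$ with bounded exponent. So the eigenvalues of all the $T_P$ on $\vv'$ have bounded order, and $\lambda'\cdot C$ has bounded denominator by (H2).

It remains to show that $\lambda''\sim_\qq0$. The image of $\zeta T_P^{u_P}-1$ is a $\qq[A]$-module of dimension at most $R$, so this operator vanishes on $\vv''$. Hence the order $e_P$ of $T_P|_{\vv''}$ modulo $A$ divides $u_P$, and
\[
B^\circ:=\sum(1-1/e_P)P\leq B.
\]
The number $(K_Z+B^\circ)\cdot C$ has bounded denominator and is at most $(K_Z+\Delta)\cdot C$. So eventually it is at most $0$. The pair $(Z,tB^\circ)$ is $\epsilon$-lc, and on a bounded log resolution the pull-back of $B^\circ$ has bounded coefficients. So eventually $(Z,B^\circ)$ is klt.

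Let $Z'\to Z$ be the normal finite level cover of $\vv''$. Then $K_{Z'}$ is the pull-back of $K_Z+B^\circ$. So $Z'$ is klt, and it is Fano or has $K_{Z'}\equiv0$. A twist of $\vv''$ extends as a local system to the smooth locus of $Z'$. In the Fano case $\pi_1(Z'_{\rm reg})$ is finite by \cite{Bra}. In the other case all its linear representations have virtually abelian image, by \cite[Theorems B and I]{GGK}. We conclude by (H4).
\end{proof}
\begin{lemma}\label{curve}
Statement {\rm(G)} holds in dimension one.
\end{lemma}
\begin{proof}
Only $Z=\pp^1$ needs a proof. Suppose there is a sequence with $\deg\Delta>2$ and $\deg\Delta\to2$. The number of points of $\supp B$ is bounded. After passing to a subsequence, each coefficient either tends to $1$ or is a constant smaller than $1$. It is enough to show that $\deg\lambda$ has bounded denominator. Indeed, $\deg\Delta$ is then a number with bounded denominator minus a nonnegative number tending to $0$, which is impossible.

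By Lemma \ref{bounded}, some coefficient tends to $1$, say the one at $\infty$. If a second one does too, then the remaining coefficients vanish and $\deg\lambda\to0$. So $\deg\lambda=0$ by Corollary \ref{gm}.

Otherwise $u_P$ is bounded for $P\neq\infty$, and at most two such points have $u_P\geq2$. If there are two, then both have $B_P=1/2$ and $u_P=2$, the remaining coefficients vanish, and $\deg\lambda\to0$. We apply Corollary \ref{gm} to the double cover branched at these two points.

If there is exactly one, we pass to the cyclic cover of degree $u_P$ branched at $P$ and $\infty$. So we may assume that $u_P=1$ for all $P\neq\infty$, while $\deg\lambda$ and the number of points of $\supp B$ remain bounded. After a twist, $c(T_P)\leq B_P$ for all $P\neq\infty$. By Lemmas \ref{rt} and \ref{theta}, the sum of the ranks of $T_P-1$ over $P\neq\infty$ is bounded. Since $T_\infty^{-1}$ is the product of these $T_P$, the rank of $T_\infty-1$ is bounded too. So all local eigenvalues have bounded order, and $\deg\lambda$ has bounded denominator.
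\end{proof}
\begin{proof}[Proof of Theorem \ref{gap}]
Each statement remains true if $\delta$ is decreased. Statement (L)$_1$ is trivial and (G)$_1$ is Lemma \ref{curve}. We proceed by induction on $d$.

\smallskip
\emph{Step 1. {\rm(L)}$_d$ and {\rm(G)}$_d$ imply {\rm(C)}$_d$.}

Suppose that $K_Z+\Delta$ is ample. Pass to a $\qq$-factorial dlt model of $(Z,\Theta)$, giving the exceptional divisors coefficient $1$ in both $\Theta$ and $\Delta$. On this model $\Delta-\Theta$ is pseudo-effective and not numerically trivial. For small $\epsilon>0$, an MMP for $K_Z+\Theta-\epsilon(\Delta-\Theta)$ ends with a Mori fiber space, and it is crepant for $K_Z+\Theta$. Let $V$ be a small $\qq$-factorialization of a general fiber. Then $V$ is klt, $(V,\Theta_V)$ is lc, $K_V+\Theta_V\equiv0$, and $K_V+\Delta_V$ is big.

Let $\delta'$ work for (L)$_d$ and (G)$_d$, and take $\delta<\delta'$. Then $(V,(1-\delta')\Delta_V)$ is klt. So $(V,\Delta_V)$ is lc and $K_V+(1-\delta')\Delta_V$ is big. This contradicts $K_V+\Theta_V\equiv0$.

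\smallskip
\emph{Step 2. {\rm(C)}$_{d-1}$ implies {\rm(L)}$_d$.}

Suppose that the lc threshold $t$ of $\Delta$ lies in $(1-\delta,1)$. An lc place $E$ of $(Z,t\Delta)$ is exceptional. Let $\pi:Z'\to Z$ be a $\qq$-factorial extraction of $E$ alone, so that $-E$ is $\pi$-ample, and let $\Delta'$ be the transform of $\Delta$. Then $K_{Z'}+E+t\Delta'$ is lc and $\pi$-trivial, while $K_{Z'}+E+\Delta'$ is $\pi$-ample.

For small $\delta$, Proposition \ref{adj} shows that $(E^\nu,\Delta_E)$ is admissible. Adjunction for $E+t\Delta'$ gives the lc pair $(E^\nu,\Theta)$, with $\Theta=(1-t)\Diff(0)+t\Delta_E$. Its boundary lies between $t$ times the boundary of $\Delta_E$ and that boundary itself. Restricting to a connected component of a general fiber of $E^\nu\to\pi(E)$ contradicts (C)$_{d-1}$.

\smallskip
\emph{Step 3. {\rm(L)}$_d$, {\rm(G)}$_{d-1}$ and {\rm(C)}$_{d-1}$ imply {\rm(G)}$_d$.}

Suppose not. Passing to log resolutions, we get a sequence of log smooth admissible pairs and numbers $t<1$ tending to $1$, such that $K_Z+\Delta$ is big and $K_Z+t\Delta$ is not pseudo-effective. An MMP for $K_Z+t\Delta$ ends with a Mori fiber space, which we again call $Z$. On it $K_Z+\Delta$ is relatively ample, and $(Z,\Delta)$ is lc by (L)$_d$. So we can increase $t$, keeping $t<1$ and $(Z,t\Delta)$ klt, until $K_Z+t\Delta$ is numerically trivial on the fibers. By (C)$_{d-1}$ the base is a point.

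By Lemma \ref{bounded} there are divisors $E$ over $Z$ whose log discrepancy $a>0$ for $(Z,t\Delta)$ tends to $0$. Extract $E$ if it is exceptional, and let $\Delta'$ be the transform of $\Delta$ with $E$ removed from the boundary. The pair $(Z,(1-a)E+t\Delta')$ is klt and
\begin{equation}\label{cy}
K_Z+(1-a)E+t\Delta'\equiv0.
\end{equation}
An MMP for $K_Z+t\Delta'\equiv-(1-a)E$ preserves these properties and ends with a Mori fiber space on which $E$ is relatively ample. The pair $(Z,E+\Delta')$ is admissible, and $K_Z+E+\Delta'\equiv aE+(1-t)\Delta'$ is relatively ample. By (C)$_{d-1}$ the base is again a point, and by (L)$_d$ the pair $(Z,E+\Delta')$ is lc. As $Z$ has Picard number one, $\Delta'\equiv\gamma E$ for some $\gamma\geq0$. We estimate $\gamma$ in two ways.

By Proposition \ref{adj}, $(E^\nu,\Delta_E)$ is an lc admissible pair, and $K_{E^\nu}+\Delta_E$ is ample. By (G)$_{d-1}$, the divisor $K_{E^\nu}+(1-\delta')\Delta_E$ is big for a fixed $\delta'>0$. Since $\Delta_E=\Diff(0)+\Delta'|_{E^\nu}$, this gives $a+(1-t)\gamma>\delta'\gamma$. Hence $\gamma\to0$.

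Now apply Proposition \ref{hyp}(2) and Theorem \ref{bz2} on a log resolution of $(Z,E+\Delta')$, and push forward to $Z$. We find that $K_Z+e_0(E+\Sigma'+N)$ is big, where $\Sigma'$ is the sum of the prime divisors $P\neq E$ with $B_P>0$ or $\rho_P>0$. As in Proposition \ref{hyp}(1), $p\Delta'-(\Sigma'+N)$ is pseudo-effective. By \eqref{cy} we get $p\gamma>1-a-e_0$. This contradicts $\gamma\to0$.
\end{proof}

\section{Iitaka Fibration}
Let $f:X\to Y$ be a model of the Iitaka fibration with $X$ and $Y$ smooth and projective. We may assume $\kappa=\dim Y>0$. We recall the canonical bundle formula of \cite{FM} in a form which keeps track of the Hodge metric; see also \cite{Kol}.

Let $\sigma^b$ be a nonzero rational section of $\omega_{X/Y}^b$ which is regular on the generic fiber. Let $\widetilde X\to X$ be an equivariant resolution of the cyclic cover on which its $b$-th root $\sigma$ is defined. The very general fiber $\widetilde F$ of $\widetilde f:\widetilde X\to Y$ is connected, it has Kodaira dimension $0$, and $\sigma$ spans $H^0(\widetilde F,\omega_{\widetilde F})$.

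Let $U\subset Y$ be a small open set over which $f$ and $\widetilde f$ are smooth and the divisor of $\sigma^b$ has no vertical components. After blowing up, we may assume that $Y\setminus U$ is a simple normal crossing divisor. By flattening, we may also assume that every prime divisor of $X$ whose image has codimension at least two is exceptional over a fixed smooth model of $X$.
\begin{definition}
For a prime divisor $P\subset Y$ put
\[
\ell_P=\min_E\frac{\ord_E(\sigma^b)}{b\,\ord_E(f^*P)},
\]
where $E$ runs over the components of $f^*P$ dominating $P$. Define $M_P$ by $\|\sigma\|=|t|^{M_P+o(1)}$, where $t$ is a local equation of $P$ and $\|\sigma\|$ is the $L^2$ norm on the fibers. We set
\[
\Delta=\sum\ell_PP,\qquad M=\sum M_PP,\qquad B=\Delta-M,\qquad D=K_Y+\Delta.
\]
\end{definition}
\begin{proposition}\label{cbf}
The divisors just defined have the following properties.
\begin{enumerate}
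\item If $b$ divides $m$, then $H^0(X,mK_X)\cong H^0(Y,\lfloor mD\rfloor)$. In particular $D$ is big.
\item The coefficients of $B$ lie in $[0,1]$. If $b$ divides $m$, then $\{mD\}\leq B$, and $B_P\geq1/2$ for every component $P$ of $\{mD\}$.
\item If $r(X)\leq r$, then $M\sim_\qq\lambda+N$, where $(Y,B+\lambda+N)$ is a log smooth admissible pair for $p=\lcm\{e\:|\:\varphi(e)\leq\max(r,50)\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from the definition of $\ell_P$ and the choice of the model; see \cite[Theorem 4.5]{FM}. Over a general point of $P$, the product of $t^{-\ell_P}\sigma$ with a local generator of $\omega_Y$ is a root of a holomorphic pluricanonical form. So it is square integrable, which gives $B_P\leq1$.

Let $E$ compute $\ell_P$ and put $u=\ord_E(f^*P)$. Restrict to a disc transversal to $P$ at a very general point. Near a general point of $E$ there are coordinates $(\tau,z)$ with $t=\tau^u$. Make the base change $t=\tau^u$ and put
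\[
\sigma_0=\tau^{u-1-u\ell_P}\sigma.
\]
The exponent lies in $\frac1b\zz$. So $\sigma_0$ is single valued on a family $\mathcal X$ over the $\tau$-disc, which over the punctured disc is birational to the pull-back of $\widetilde X$ twisted by some $\zeta\in\mu_b$. In our coordinates $\sigma_0$ is a unit times $dz$, so the cyclic cover is \'etale there. Hence we can choose $\mathcal X$ to be a manifold, projective over the disc, which contains a polydisc $\Omega$ with coordinates $(\tau,z)$ on which $\sigma_0$ has no zeros. We have
\[
\|\sigma_0\|=|\tau|^{-\alpha+o(1)},\qquad\alpha=1-u(1-B_P).
\]
Integrating over the slices of $\Omega$ gives $\alpha\geq0$, that is, $B_P\geq1-1/u$. Since $ub\ell_P\in\zz$, this proves (2).

We turn to (3). Let $\vv=R^1\widetilde f_*\zz$ on $U$ and $A=\mu_b$. The Albanese map $a:\widetilde F\to\Alb(\widetilde F)$ is surjective with connected fibers by \cite{Kaw}. By \cite[Theorem 5.2]{HPS}, its general fiber $G$ has Kodaira dimension $0$ and $a_*\omega_{\widetilde F}$ is trivial. Write $\sigma=a^*\omega\wedge\psi$, where $\omega$ is a nonzero top form on $\Alb(\widetilde F)$. Then $\psi$ generates $a_*\omega_{\widetilde F/\Alb(\widetilde F)}$. The $L^2$ metric on this line bundle is semipositive, so $-\log\|\psi\|$ is plurisubharmonic on a compact variety, hence constant. By the curvature formula for Hodge bundles, $\psi$ is flat for the Gauss--Manin connection. By the invariant cycle theorem \cite{Del}, its class lies in the image of $H^k(\widetilde F,\cc)\to H^k(G,\cc)$.

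For $U$ small enough, the images of $H^k(\widetilde F,\qq)$ form a polarizable variation of Hodge structure on $U$ with $h^{k,0}=1$. Let $\mathbb T$ be the irreducible summand containing the $(k,0)$-part. It is stable under $\mu_b$. Its very general fiber is the Hodge structure generated by $H^{k,0}(G)$, so it has rank $r(X)$. Let $N$ be the nef divisor attached by (H1) to its top Hodge line. The local eigenvalues of $\mathbb T$, and of its pull-backs and twists, have order dividing $p$. So we may take $pN$ to be integral. By Fubini's theorem $\|\sigma\|=\|\omega\|\,\|\psi\|$ up to a constant, and therefore $M\sim_\qq\lambda+N$.

It remains to check condition (3) of Definition \ref{adm}, with $u$ and $\zeta$ as above. The monodromy of $\mathcal X$ on the first cohomology is $\zeta T_P^u$; put $c=c(\zeta T_P^u)$. Let $\omega_1,\dots,\omega_g$ be the frame of $\ff$ dual to the frame of (H2). Now take $\omega=\omega_1\wedge\dots\wedge\omega_g$ and write $\sigma_0=a^*\omega\wedge\psi$. Then $\|\omega\|=|\tau|^{-c+o(1)}$, so $\|\psi\|=|\tau|^{c-\alpha+o(1)}$. As $\psi$ is a section of the top Hodge line of the twist of $\mathbb T$, we have $\alpha-c\in\frac1p\zz$.

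We claim that $\|\psi\|$ is bounded away from $0$. Fix a K\"ahler form on $\mathcal X$. The Hodge norm of a holomorphic one-form on a fiber is comparable to its $L^2$ norm. By the mean value inequality, this bounds its pointwise norm on a smaller polydisc $\Omega'\subset\Omega$, uniformly in $\tau$. So evaluation on $\partial/\partial z_i$ at $(\tau,z)$, for fixed $z$, is a section of $\ff^\vee$ of bounded norm, and it lies in the canonical extension. This means that the relative one-forms $\omega_j$ extend holomorphically across $\tau=0$ on $\Omega'$. Shrinking $\Omega'$, we may assume that they are bounded. Since $\sigma_0$ has no zeros, the pointwise norm of $\psi|_G$ is bounded below on $G\cap\Omega'$. Choose a general Albanese fiber $G$ passing close to the center of $\Omega'$. By Lelong's inequality the volume of $G\cap\Omega'$ is bounded below, and the claim follows.

Thus $c\leq\alpha\leq1$. By Lemma \ref{rt} we have $c\in\frac1p\zz$, and hence $\alpha\in\frac1p\zz$.
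\end{proof}
To pass to pluricanonical maps we use the main result of \cite{DC}.
\begin{lemma}\label{bir}
Suppose that $cD-H$ is pseudo-effective, where $c>0$ and $|H|$ defines a birational map on $Y$. Then $|mK_X|$ defines the Iitaka fibration for every
\[
m>1+c\left(\binom{\kappa+2}{2}+1\right)
\]
divisible by $b$.
\end{lemma}
\begin{proof}
Let $\pi:Y'\to Y$ resolve $|H|$, let $H'$ be the free part, and put $j=\binom{\kappa+2}2+1$. The divisor
\[
J=\lfloor mD\rfloor-K_Y=(m-1)D+M+(B-\{mD\})
\]
is integral, and $\pi^*J-jH'$ is big by Proposition \ref{cbf}. As $H'$ is big and nef, \cite[Theorem 1.3]{DC} shows that $|K_{Y'}+\pi^*J|$ is birational. So $|\lfloor mD\rfloor|$ is birational, and we apply Proposition \ref{cbf}(1).
\end{proof}
\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{cbf} and Theorem \ref{gap}, $K_Y+(1-\delta)\Delta$ is big, where $p$ and $\delta$ depend only on $\kappa$ and $r$. Put $j=(p-1)/\delta$. Then
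\[
K_Y+p\Delta=(1+j)D-j\bigl(K_Y+(1-\delta)\Delta\bigr).
\]
By Proposition \ref{hyp}, the divisor $K_Y+\Sigma+N$ is big and $(1+j)D-(K_Y+\Sigma+N)$ is pseudo-effective. By Theorem \ref{bz2}, Lemma \ref{bir} applies with $c=m_0(1+j)$. Finally the Iitaka volume of $X$ is the volume of $D$, which is at least $c^{-\kappa}$.
\end{proof}
\begin{proof}[Proof of Corollary \ref{irreg}]
We have $\kappa+\dim G=\dim X-q(\widetilde F)\leq d$. By \cite{OAI2} and \cite{OAI3}, $G$ has a good minimal model. It has canonical singularities and trivial canonical class, since $\kappa(G)=0$ and $h^0(G,\omega_G)=1$. By \cite[Theorem 1.1(i)]{HLS}, the rank of the Hodge structure generated by the top form of such a variety is bounded in terms of its dimension. So $r(X)$ is bounded in terms of $d$. Finally, $|mK_F|\neq\emptyset$ if and only if $b$ divides $m$.
\end{proof}
\begin{proof}[Proof of Theorem \ref{nonuni}]
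The divisor $K_Y$ is pseudo-effective by \cite{BDPP}. Put $\Lambda=\lceil b\Delta\rceil=bB+\{-b\Delta\}+bM$. By Proposition \ref{cbf}(2), $\{-b\Delta\}\leq2B$. The pair $(Y,\Lambda/4b)$, with nef part $M/4$, is $\frac12$-lc, and $K_Y+\Lambda/4b$ is big. Its minimal model $Y'$ is $\frac12$-lc. On $Y'$ the integral divisor $J=4bK_{Y'}+\Lambda_{Y'}$ is big and nef, and $J-K_{Y'}$ is pseudo-effective. Under these conditions \cite[Theorem 1.1]{Bir2} gives $m_1$, depending only on $\kappa$, such that $|m_1J|$ is birational. Hence so is $|m_1(4bK_Y+\Lambda)|$. Since $4bD-(4bK_Y+\Lambda)$ is pseudo-effective, Lemma \ref{bir} applies with $c=4bm_1$.
\end{proof}
We now show that over a rational base the Albanese fiber $G$ does matter. The ingredients, a Sylvester hypersurface and a torsion point of an elliptic curve, are those used in \cite{ETW} to produce Calabi--Yau varieties of large index.
\begin{example}\label{example}
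Let $s_0=2$ and $s_{i+1}=s_i^2-s_i+1$. Fix $d\geq3$ and put $e=s_d-1$ and $a_i=e/s_i$ for $i<d$, so that $1+\sum a_i=e$. Let $S\to\pp^1$ be a Halphen surface of index $e$, with multiple fiber $eF_0$ and $K_S\sim-F_0$. Put $L=2F_0$, and let $h\in H^0(S,eL)$ vanish on two general fibers. Take the bundle over $S$ with fiber $\pp(1,a_0,\dots,a_{d-1})$ in which the coordinate $y_i$ has values in $L^{a_i}$. Let $\pi:X\to S$ be the hypersurface
\[
y_0^{s_0}+\dots+y_{d-1}^{s_{d-1}}=h\,x^e.
\]
It is quasi-smooth and $K_X=\pi^*(K_S+L)=\pi^*F_0$. So $X$ has Gorenstein quotient singularities, which are canonical, and
\[
h^0(X,mK_X)=h^0(S,mF_0)=1+\lfloor m/e\rfloor.
\]
The Iitaka fiber is the product of an elliptic curve and a Calabi--Yau hypersurface of dimension $d-1$. A resolution of $X$ thus has $\kappa=b=1$ and $\dim X-q(F)=d$, and $|mK_X|$ defines its Iitaka fibration only for $m\geq e$. Hence $m(d)\geq s_d-1\geq2^{2^{d-1}}$.
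\end{example}
Our argument uses that the group $A$ commutes with the monodromy. It therefore sees only the abelian factors of $F$ which appear on the cyclic cover $\widetilde F$. This leaves the following problem.
\begin{question}
Does Corollary \ref{irreg} remain true if $q(F)$ is replaced by the largest irregularity of a quasi-\'etale cover of a minimal model of $F$?
\end{question}

\end{document}
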